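\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\conv}{conv}

\title{Large Planar Point Sets Contain $\ell$ Collinear Points or a Surplus of Empty Triangles, and Related Results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every sufficiently large set of $n$ points in the plane with no $\ell$ collinear, the number of empty triangles exceeds twice the number of visible pairs by $\Omega_\ell(n^2)$. In general position this gives $(1+\gamma)n^2$ empty triangles for an absolute constant $\gamma>0$, which answers a question of B\'ar\'any and K\'arolyi. We also prove that every sufficiently large $c$-colored point set in general position contains a monochromatic triangle with at most $\lfloor (c-1)/2\rfloor$ interior points. This matches the lower bound of Basu, Basu, Bhattacharya, and Das for every $c$.
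\end{abstract}

\section{Introduction}

Let $P\subset\R^2$ be finite. Two points of $P$ are \emph{visible} if no point of $P$ lies strictly between them, and the visible pairs are the edges of the \emph{visibility graph} $\V_P$. A \emph{$k$-hole} is a set of $k$ points of $P$ in strictly convex position whose closed convex hull contains no other point of $P$. We write $h_k(P)$ for the number of $k$-holes, and call the $3$-holes \emph{empty triangles}. Every hole is a clique of $\V_P$.

K\'ara, P\'or, and Wood~\cite{KPW} conjectured that a large point set with no $\ell$ collinear points has a large clique in $\V_P$. Abel et al.~\cite{Abel} obtained a $5$-clique by finding a $5$-hole, and Bar\'at et al.~\cite{Barat} showed that $328\ell^2$ points suffice for this. For $\ell=4$, Bonnet~\cite{Bonnet} found a $6$-clique (see also~\cite{Cambie}). Bhattacharya, Das, Islam, Mohapatra, and Sen~\cite{Source} then found $K_7$ minus an edge, and every fixed $5$-colorable graph, by comparing visible and non-visible pairs over sliding intervals.

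All these results separate sets of bounded collinearity from the square grid, whose visibility graph is $4$-colorable. In this paper we ask whether that separation already shows in the number of empty triangles, and to leading order. Every large set has at least $2|E(\V_P)|-o(|P|^2)$ empty triangles (see Lemma~\ref{lem:surplus}). The grid has at most $2|E(\V_P)|$, because each visible pair is the widest side, in a generic direction, of at most two empty triangles.

For sets in \emph{general position} (no three points collinear) this is a classical problem. Let $h_k(n)$ be the minimum of $h_k(P)$ over such sets of size $n$. B\'ar\'any and F\"uredi~\cite{BF} proved that $h_3(n)\ge n^2-O(n\log n)$, and B\'ar\'any and Valtr~\cite{BV} proved that $h_3(n)\le(1.6196+o(1))n^2$. B\'ar\'any and K\'arolyi~\cite{BK} asked whether $h_3(n)\ge(1+\gamma)n^2$ for some $\gamma>0$; see also \cite[Problem~1]{AS}. The best known lower bound is $n^2+\Omega(n\log^{2/3}n)$, due to Aichholzer et al.~\cite{Aich}. Our first result answers the question, and it allows collinearities.

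\begin{theorem}\label{thm:surplus}
For every $\ell\ge3$ there are $\gamma_\ell>0$ and $N_\ell$ such that every set $P\subset\R^2$ of $n\ge N_\ell$ points contains $\ell$ collinear points or satisfies
$$h_3(P)\ge 2|E(\V_P)|+\gamma_\ell n^2.$$
\end{theorem}

The proof is in Section~\ref{sec:surplus}, and Section~\ref{sec:overview} gives an outline. The grid shows that some bound on collinearity is needed. The construction in~\cite{BV} shows that the surplus cannot be of larger order.

\begin{corollary}\label{cor:gp}
There is $\gamma>0$ such that, for all sufficiently large $n$,
$$h_3(n)\ge(1+\gamma)n^2,\qquad h_4(n)\ge\left(\tfrac12+\gamma\right)n^2,\qquad h_5(n)\ge\gamma n^2.$$
\end{corollary}

\begin{remark}
The first inequality is the strongest: Pinchasi, Radoi\v{c}i\'c, and Sharir~\cite{PRS} showed that it implies the other two. A lower bound on $h_5$, such as the recent bounds $\Omega(n^{20/11})$ of Astudillo-Marb\'an and Sol\'e-Pi~\cite{AS} and $\Omega(n^{3/2})$ of Nicol\'as~\cite{Nicolas}, does not directly give a surplus of the same order. By an identity of Garc\'ia~\cite{Garcia}, the surplus counts certain triangles inside $5$-holes, and many $5$-holes may share one such triangle. We therefore have to count distinct triangles throughout.
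\end{remark}

Next, we consider triangles in colored sets. Devillers, Hurtado, K\'arolyi, and Seara~\cite{DHKS} showed that three colors suffice to avoid monochromatic empty triangles. Let $\lambda(c)$ be the least $s$ such that every sufficiently large $c$-colored set in general position has a monochromatic triangle with at most $s$ interior points. Basu, Basu, Bhattacharya, and Das~\cite{Basu} proved that $\lfloor(c-1)/2\rfloor\le\lambda(c)\le c-2$ for $c\ge2$. Cravioto-Lagos et al.~\cite{Crav} lowered the upper bound to $c-3$ for $c\ge4$. See~\cite{Many,Polygons} for recent work on this problem. Our second result shows that the lower bound is the truth.

\begin{theorem}\label{thm:color}
For every $c\ge1$ there is $M_c$ such that every $c$-colored set of at least $M_c$ points in general position contains a monochromatic triangle with at most $\lfloor(c-1)/2\rfloor$ interior points. Hence $\lambda(c)=\lfloor(c-1)/2\rfloor$.
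\end{theorem}

The proof is in Section~\ref{sec:color}. The constant $\gamma_\ell$ that we obtain is extremely small, and our proof of Theorem~\ref{thm:color} gives no explicit value of $M_c$. We prove no new case of the conjecture of K\'ara, P\'or, and Wood, and we leave the following question open.

\begin{question}
Does $h_3(n)/n^2$ converge, and if so, to what value?
\end{question}

\subsection{Overview of the Proofs and New Technical Ingredients}\label{sec:overview}

For Theorem~\ref{thm:surplus}, we count \emph{extendable flags}: triangles formed by a side of a $5$-hole and the opposite vertex. As in~\cite{AS,Nicolas}, we cut the angular order around each point into windows of bounded size, each containing a $5$-hole. The difficulty is that one $5$-hole may serve many windows. In that case some edge supports many empty triangles. Those that are not extendable have their apexes on a convex chain, which bounds the convex hull of the points in a half-plane.

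The main new ingredient is that two such chains cross only a bounded number of times. Sz\'ekely's crossing-number method~\cite{Szekely} then shows that long chains account for few triangles, unless some chain has linear length (Lemma~\ref{lem:tail}). We treat that case separately (Lemma~\ref{lem:convex}). Finally, Lemma~\ref{lem:surplus} converts extendable flags into a surplus of empty triangles.

For Theorem~\ref{thm:color}, triangulating the color classes suffices unless some class has linearly many hull vertices. In that case we slide an interval along this hull, in the spirit of~\cite{Source}, and compare the points inside a triangle with the points near its sides. The comparison shows that only $O(n/D)$ points lie at depth about $D$ from the hull (Lemma~\ref{lem:depth}). We then prove that such a sparse depth profile forces a large hole (Proposition~\ref{ppn:hole}). This is an averaged analogue of Valtr's theorem~\cite{Valtr} that large sets with boundedly many points in every triangle have large holes.

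\subsection{AI Declaration}

The proofs and the text of this paper were produced by an AI model. They have not been refereed or formally verified.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:surplus}, $P$ is a set of $n$ points with no $\ell$ collinear, and $n$ is large in terms of $\ell$. We may assume that the points have distinct $x$-coordinates. Polygons are closed. An \emph{island} is a set $Q\subseteq P$ with $P\cap\conv Q=Q$. A hole of an island is a hole of $P$.

An \emph{edge} is an ordered visible pair $f=(a,b)$, and $H_f$ is the open half-plane to its left. Let $V(f)$ be the set of $v\in P\cap H_f$ such that $abv$ is an empty triangle. A \emph{flag} is a pair $(f,v)$ with $v\in V(f)$, so there are $3h_3(P)$ flags. A flag $(f,v)$ is \emph{extendable} if some $5$-hole has $f$ as a side and $v$ as the opposite vertex. Let $X$ be the number of extendable flags.

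Two edges $e$ and $f$ \emph{face} each other if
$$e\subset H_f,\qquad f\subset H_e,\qquad P\cap H_e\cap H_f=\emptyset.$$
Let $w(f)$ be the number of edges facing $f$. These edges lie on the boundary of $\conv(P\cap H_f)$. Facing pairs appear in~\cite{PRS}. In general position, part (ii) of the next lemma is essentially due to Nicol\'as~\cite{Nicolas}.

\begin{lemma}\label{lem:stair}
Let $f=(a,b)$ be an edge with $P\cap H_f\ne\emptyset$. For $v\in H_f$, let $\alpha(v)$ and $\beta(v)$ be the angles of the triangle $abv$ at $a$ and at $b$.
\begin{enumerate}
\item[(i)] The set $V(f)$ can be listed as $v_1,\dots,v_d$ with $\alpha$ strictly increasing and $\beta$ strictly decreasing. Each quadrilateral $abv_iv_{i+1}$ is a $4$-hole.
\item[(ii)] Exactly $w(f)+1$ of the flags $(f,v_i)$ are not extendable.
\end{enumerate}
In particular, for any $\alpha_0$ and $\beta_0$, the points of $V(f)$ with $\alpha<\alpha_0$ and $\beta<\beta_0$ are consecutive in the list.
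\end{lemma}

\begin{proof}
Take $a=(0,0)$ and $b=(1,0)$. On $H_f$ we use the coordinates
$$(-\cot\alpha,-\cot\beta)=\left(-\frac xy,\frac{x-1}y\right).$$
This change of coordinates is projective, so it preserves convexity. A line has negative slope in the new coordinates exactly when $a$ and $b$ lie strictly on one side of it, and that side is then the lower side. A point $z\in H_f$ lies in the triangle $abv$ exactly when $z\le v$ coordinatewise. Thus $V(f)$ is the set of minimal elements of $P\cap H_f$, which gives the list.

Suppose that $v_{i_1},\dots,v_{i_r}$, with $i_1<\dots<i_r$, is a strictly concave chain. Together with $a$ and $b$, it forms a strictly convex polygon. The part of this polygon in $H_f$ consists of the points that are coordinatewise at most some point of the chain. If the polygon is not a hole, it therefore contains a minimal element $v_m$ that is not one of its vertices, and $i_1<m<i_r$. This proves (i).

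Let $\Gamma$ be the lower convex hull of $v_1,\dots,v_d$. Its sides have negative slopes, and each point of $P\cap H_f$ dominates some $v_i$. Hence the edges facing $f$ are exactly the segments between consecutive points of $V(f)$ on $\Gamma$. So $\Gamma$ contains $w(f)+1$ points of $V(f)$.

If $(f,v_i)$ is extendable, the neighbors of $v_i$ in the $5$-hole are points $v_j,v_k$ with $j<i<k$, and $v_i$ is strictly above the segment $v_jv_k$. Thus $v_i\notin\Gamma$. Conversely, suppose that $v_i\notin\Gamma$. Choose $j<i<k$ such that $v_i$ is strictly above $v_jv_k$, with $k-j$ minimal. If the pentagon $abv_jv_iv_k$ contained another point $v_m$, say with $j<m<i$, then $v_i$ would be strictly above $v_mv_k$. This contradicts minimality, so the pentagon is a $5$-hole.
\end{proof}

\begin{observation}\label{obs:quad}
If a $4$-hole is not a subset of a $5$-hole, then its opposite sides, directed counterclockwise, face each other.
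\end{observation}

\begin{proof}
Suppose that the opposite sides $e$ and $f$ do not face each other. Then $H_e\cap H_f$ contains a point of $P$ beyond one of the other two sides, say $g$. Among such points, one nearest to the line of $g$ extends the $4$-hole to a $5$-hole.
\end{proof}

\section{A Crossing Bound for Facing Edges}

We use the crossing lemma~\cite{ACNS}: a drawing of a simple graph with $n$ vertices and $m\ge4n$ edges has at least $m^3/(64n^2)$ crossing pairs of edges.

\begin{lemma}\label{lem:cross}
For every set $F$ of edges, at most $8n+12(n|F|)^{2/3}$ edges face a member of $F$.
\end{lemma}

\begin{proof}
Draw these edges as segments, ignoring their directions. They join visible pairs, so no segment passes through a point of $P$ and no two segments overlap. Edges facing the same $f$ do not cross.

Suppose that $e$ faces $f$, that $e'$ faces $f'$, and that $e$ crosses $e'$. One endpoint of $e$ lies in $H_{e'}$, so it does not lie in $H_{f'}$. The crossing point does lie in $H_{f'}$. Hence $e$ has exactly one endpoint in $H_{f'}$. The edges facing $f$ lie along the boundary of a convex set, so at most two of them have this property. Likewise, there are at most two choices for $e'$.

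The drawing thus has at most $4\binom{|F|}2\le2|F|^2$ crossings. By the crossing lemma, it has at most $4n+6(n|F|)^{2/3}$ segments. Each segment has two directions.
\end{proof}

\begin{lemma}\label{lem:tail}
There is an absolute constant $C_0$ with the following property. If $w(f)\le W$ for every edge $f$, then for every $D\ge1$,
$$\sum_{f:\,w(f)\ge D}w(f)\le C_0\left(\frac{n^2}D+nW\right).$$
\end{lemma}

\begin{proof}
Call the sum $M$. For $1\le2^j\le W$, put $D_j=\max\{D,2^j\}$. Let $m_j$ be the number of ordered facing pairs $(e,f)$ with $2^j\le w(e)<2^{j+1}$ and $w(f)\ge D_j$. Facing is symmetric, so we may order each pair counted by $M$ so that $w(e)\le w(f)$. This gives $M\le2\sum_jm_j$.

There are at most $M/D_j$ edges $f$ with $w(f)\ge D_j$. Put each of them in $F$ independently with probability $2^{-j-1}$. Suppose that $e$ is the first member of $r$ pairs counted by $m_j$. Then $r<2^{j+1}$, so $e$ faces a member of $F$ with probability at least $r/2^{j+2}$. Lemma~\ref{lem:cross} and Jensen's inequality give
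$$\frac{m_j}{2^{j+2}}\le8n+12\left(\frac{nM}{2^jD_j}\right)^{2/3}.$$
We have $\sum_j2^j\le2W$ and $\sum_j2^{j/3}D_j^{-2/3}\le10D^{-1/3}$. Therefore
$$M\le128nW+960(nM)^{2/3}D^{-1/3}.$$
It follows that $M\le256nW$ or $M\le1920^3n^2/D$.
\end{proof}

\section{Proof of Theorem~\ref{thm:surplus}}\label{sec:surplus}

We first show that there are many extendable flags.

\begin{proposition}\label{ppn:flags}
We have $X=\Omega_\ell(n^2)$.
\end{proposition}

The proof splits into two cases. Both use the following pigeonhole argument.

\begin{observation}\label{obs:gap}
Consider a list of $m$ sets, each with at most $K$ points. Let $\mu(u,v)$ be the number of sets in the list that contain both $u$ and $v$. For any increasing sequence $1=t_0<t_1<\dots<t_{K^2}$, there is $i<K^2$ such that at least $m/K^2$ of the sets contain no pair with $t_i<\mu\le t_{i+1}$.
\end{observation}

\begin{proof}
Each set has fewer than $K^2$ pairs, so it avoids one of the $K^2$ ranges.
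\end{proof}

When we apply this, we write $t=t_i$ and $T=t_{i+1}$, and we call the sets that avoid the range \emph{regular}. A pair is \emph{light} if $\mu\le t$ and \emph{heavy} if $\mu>T$. Every pair in a regular set is light or heavy, and there are at most $K^2m/(2T)$ heavy pairs in all.

\begin{lemma}\label{lem:windows}
There is $\varepsilon=\varepsilon(\ell)>0$ such that, if $w(f)\le\varepsilon n$ for every edge $f$, then $X=\Omega_\ell(n^2)$.
\end{lemma}

\begin{proof}
Put $K_0=328\ell^2$ and $K=K_0+\ell$. For each $p\in P$, group the points to the right of $p$ by the ray from $p$ on which they lie. Cut the sequence of rays into consecutive groups, each carrying between $K_0$ and $K$ points, and discard fewer than $K_0$ leftover points. If $B$ is the set of points in one group, we call $(p,B)$ a \emph{window}. Both $B$ and $B\cup\{p\}$ are islands, and $B$ contains a $5$-hole by~\cite{Barat}. The number of windows lies between $n^2/(3K)$ and $n^2$.

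Apply Observation~\ref{obs:gap} to the sets $B$, with
$$t_{i+1}=(At_i)^2,\qquad A=24K^3(2K^2+C_0).$$
At least $n^2/(3K^3)$ windows are regular. In a window $(p,B)$, call a pair of $B$ \emph{radial} if it is collinear with $p$. We assign a flag to each regular window as follows.

\smallskip\noindent
\emph{Case 1: No non-radial pair of $B$ is heavy.} Assign any extendable flag of a $5$-hole in $B$. Its triangle has a non-radial side, and this side is light.

\smallskip\noindent
\emph{Case 2: Some non-radial pair of $B$ is heavy.} Choose such a pair $\{u,v\}$ so that the triangle $puv$ contains the fewest points of $P$. A point $z\in P$ strictly between $u$ and $v$ would belong to every island containing $u$ and $v$. Then $\{u,z\}$ would be a better choice, so $u$ and $v$ are visible.

Let $z$ be a point of $P$ in the triangle $puv$ that is off the line $uv$ and nearest to it. Then $uvz$ is an empty triangle. Assign the flag with side $uv$ and apex $z$. If $z\ne p$, then $z\in B$, and one of $\{u,z\}$ and $\{v,z\}$ is non-radial. Its triangle with $p$ contains fewer points than $puv$, so this pair is light.

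\smallskip
In both cases, either the apex of the flag is $p$, in which case the flag determines the window, or the triangle lies in $B$ and has a light side. So each flag is assigned to at most $t+1\le2t$ windows. We obtain at least $n^2/(6K^3t)$ distinct flags, each of which is extendable or has a heavy edge.

There are at most $K^2n^2/T$ heavy edges, counting both directions. Apply Lemma~\ref{lem:stair}(ii), and then Lemma~\ref{lem:tail} with $D=\sqrt T=At$. The number of non-extendable flags with a heavy edge is at most
$$\sum_{f\text{ heavy}}(w(f)+1)\le\frac{(D+1)K^2n^2}T+C_0\left(\frac{n^2}D+\varepsilon n^2\right)\le\frac{n^2}{24K^3t}+C_0\varepsilon n^2.$$
With $\varepsilon=1/(24C_0K^3t_{K^2})$, we conclude that $X\ge n^2/(12K^3t_{K^2})$.
\end{proof}

For sets in general position, the analogue of the next lemma for $5$-holes was proved in~\cite{AS}. Here we need distinct flags.

\begin{lemma}\label{lem:convex}
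Fix $\varepsilon>0$. If $n$ is large and $P$ contains $d\ge\varepsilon n$ points in strictly convex position, then $X=\Omega_\varepsilon(n^2)$.
\end{lemma}

\begin{proof}
Let these points be $q_1,\dots,q_d$ in cyclic order. For nonadjacent vertices $a=q_j$ and $p$, let $R(a,p)$ be the quadrilateral $q_{j-1}q_jq_{j+1}p$. For fixed $p$, each point other than $p$ lies in at most three of these quadrilaterals. Together they therefore contain at most $4n$ points of $P$, counted with multiplicity.

Put $K=\lceil16/\varepsilon\rceil$, and call $p$ \emph{good} for $a$ if $R(a,p)$ contains at most $K$ points of $P$. At most $d^2/4$ nonadjacent pairs $(a,p)$ are not good, so at least $d^2/2$ are good. Hence at least $d/4$ vertices $a$ have at least $d/4$ good vertices $p$. Fix such a vertex $a=q_j$. It suffices to find $\Omega_\varepsilon(d)$ extendable flags whose edge has $a$ as an endpoint.

Apply Observation~\ref{obs:gap} to the sets $P\cap R(a,p)$ with $p$ good, taking $t_i=A^i$ and $A=24K^4$. At least $d/(4K^2)$ vertices $p$ are regular, and there are at most $K^2d/(2At)$ heavy pairs. Call a pair $\{u,v\}\subset P\cap R(a,p)$ \emph{transversal} if $uavp$ is a strictly convex quadrilateral, in this order. The pair $\{q_{j-1},q_{j+1}\}$ is transversal, and it is heavy because $d$ is large. For each regular $p$, choose a heavy transversal pair $\{u,v\}$ so that $uavp$ contains the fewest points of $P$.

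Suppose that the triangle $uav$ contains a fourth point $y\in P$. Every quadrilateral $R(a,p')$ that contains $u$ and $v$ also contains $y$. Hence $\{u,y\}$ and $\{v,y\}$ are heavy. If $y$ were off the line $ap$, one of these pairs would be a better choice. So $y$ lies on the segment $ap$, and $y$ determines $p$. As $y$ belongs to a heavy pair, this happens for at most $K^2d/A$ vertices $p$. We discard them. For the remaining ones, $uav$ is an empty triangle.

Let $z$ be a point of $P$ in the triangle $uvp$ that is off the line $uv$ and nearest to it. Then $uavz$ is a $4$-hole. If $z$ is off the line $ap$, then one of $\{u,z\}$ and $\{v,z\}$ is transversal and has fewer points in its quadrilateral. Therefore
\begin{equation}\label{eq:alt}
z\text{ lies on the line }ap,\quad\text{or one of }\{u,z\},\{v,z\}\text{ is light.}
\end{equation}
In particular, a given choice of $\{u,v\}$ and $z$ arises from at most $t+1$ vertices $p$.

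For fixed $\{u,v\}$, the points $z'$ for which $uavz'$ is a $4$-hole form a consecutive part of the list in Lemma~\ref{lem:stair}. Discard $p$ if its point $z$ is the first or the last in this part. This removes at most $2(t+1)K^2d/(2At)\le2K^2d/A$ further vertices. At least $d/(8K^2)$ vertices $p$ remain.

For a remaining $p$, each of the two neighbors of $z$ in the list extends $uavz$ to a $5$-hole, by Lemma~\ref{lem:stair}(i). In one of these holes $z$ is opposite the side $au$, and in the other it is opposite the side $av$. So both flags are extendable. Assign to $p$ the flag with side $av$ if $\{v,z\}$ is light, and the flag with side $au$ otherwise. By~\eqref{eq:alt}, each flag is assigned to at most $t+1\le2A^{K^2}$ vertices $p$. This gives the required $\Omega_\varepsilon(d)$ flags.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ppn:flags}]
Take $\varepsilon$ from Lemma~\ref{lem:windows}. By that lemma, we may assume that $w(f)>\varepsilon n$ for some $f$. Each side of $\conv(P\cap H_f)$ contains fewer than $\ell$ of the edges facing $f$. So this polygon has at least $\varepsilon n/\ell$ vertices, and Lemma~\ref{lem:convex} applies.
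\end{proof}

It remains to pass from flags to triangles. The first step of the next proof follows B\'ar\'any and F\"uredi~\cite{BF}.

\begin{lemma}\label{lem:surplus}
Let $\sigma=h_3(P)-2|E(\V_P)|$. Then $X\le39\sigma+O(n\log n)$.
\end{lemma}

\begin{proof}
Write $E=E(\V_P)$. For a visible pair $ab$, with $a$ to the left of $b$, an \emph{apex} is a point $v$ such that $avb$ is an empty triangle with leftmost vertex $a$ and rightmost vertex $b$. Let $\tau(ab)$ be the number of apexes, so that $\sigma=\sum_{ab\in E}(\tau(ab)-2)$. If the vertical strip between $a$ and $b$ contains a point of $P$ above the segment, then such a point nearest to the line $ab$ is an apex. The same holds below the segment.

\smallskip\noindent
\emph{Step 1: The number $Z$ of visible pairs with $\tau\le1$ is $O(n\log n)$.}
By symmetry, consider such pairs with no apex above. Call $b$ a \emph{record} of $a$ if $b$ is to the right of $a$ and all points between them in the $x$-order lie strictly below the line $ab$. If $z$ and $b$ are consecutive records of $a$, then $z$ is an apex of $ab$.

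Split a run of consecutive points in the $x$-order into halves $L$ and $R$. Let $a\in L$, and let $b\in R$ be a record of $a$. Then $ab$ has an apex in $R$, unless $b$ is the first record of $a$ in $R$. By reflection, $ab$ has an apex in $L$, except for at most one $a$ for each $b$. So at most $|L|+|R|$ of these pairs have $\tau\le1$. Recursive halving proves the claim.

\smallskip\noindent
\emph{Step 2: Most visible pairs give two facing pairs.}
Let $U$ be the sum of $\tau(ab)$ over the pairs with $\tau(ab)\ge3$. Then $\sigma\ge U/3-2Z$, that is,
\begin{equation}\label{eq:U}
U\le3\sigma+6Z.
\end{equation}
If $\tau(ab)=2$, then $a$, $b$, and the two apexes form a $4$-hole $Q_{ab}$. This is clear when the apexes are on opposite sides of $ab$, and it follows from Lemma~\ref{lem:stair} when they are on the same side. Different pairs give different $4$-holes.

Suppose that $Q_{ab}\cup\{z\}$ is a $5$-hole. Since $\tau(ab)=2$, the point $z$ lies to the left of $a$ or to the right of $b$. The leftmost and rightmost vertices of a $5$-hole have at least three apexes. Hence the triangle $abz$ is counted by $U$. One triangle arises in this way from at most two pairs $ab$.

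Thus at least $|E|-Z-3U$ of the holes $Q_{ab}$ do not extend to a $5$-hole. By Observation~\ref{obs:quad}, each of them gives two unordered facing pairs. So
\begin{equation}\label{eq:w}
\sum_fw(f)\ge4(|E|-Z-3U).
\end{equation}

\smallskip\noindent
\emph{Step 3: Counting flags.}
All but at most $n$ of the $2|E|$ edges $f$ have $P\cap H_f\ne\emptyset$. By Lemma~\ref{lem:stair}(ii), \eqref{eq:w}, and \eqref{eq:U},
$$X\le3h_3(P)-\sum_fw(f)-(2|E|-n)\le3\sigma+4Z+12U+n\le39\sigma+76Z+n.\qedhere$$
\end{proof}

Proposition~\ref{ppn:flags} and Lemma~\ref{lem:surplus} give $\sigma=\Omega_\ell(n^2)$. This proves Theorem~\ref{thm:surplus}.\hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{cor:gp}]
Take $\ell=3$, so that $2|E(\V_P)|=n^2-n$. The bound on $h_3$ follows. A pair $ab$ forms the leftmost and rightmost vertices of at least $\tau(ab)-1$ four-point holes: combine two apexes on opposite sides, or two consecutive apexes if all are on one side. Hence $h_4(P)\ge h_3(P)-\binom n2$. Finally, $5h_5(P)\ge X$.
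\end{proof}

\section{Proof of Theorem~\ref{thm:color}}\label{sec:color}

In this section $P$ is in general position. Suppose that $q_i$, for $i\in\Z_N$, are points of $P$ in convex position, listed in cyclic order. We consider only intervals $[a,b]$ of $\Z_N$ whose length $b-a$ is at most $N/10$. A point is \emph{under} $[a,b]$ if it lies in the interior of $\conv\{q_a,q_{a+1},\dots,q_b\}$. We use three elementary facts about a point $z\in P$.
\begin{itemize}
\item If $z$ is under an interval, then it is under every interval containing it.
\item Any two intervals that $z$ is under overlap in an interval of positive length. In particular, $z$ is under at most $r$ intervals of length $r$.
\item For $u<v<w$, the point $z$ is interior to the triangle $q_uq_vq_w$ if and only if it is under $[u,w]$ but under neither $[u,v]$ nor $[v,w]$.
\end{itemize}
The \emph{depth} $d(z)$ is the least length of an interval that $z$ is under. If there is no such interval, then $d(z)=\infty$.

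\begin{proposition}\label{ppn:hole}
For all $k\ge3$ and $C\ge1$, the following holds when $N$ is sufficiently large. If, for every $D\ge1$, at most $CN/D$ points $z\in P$ satisfy $D\le d(z)\le N/100$, then $P$ has a $k$-hole.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples with $N\to\infty$. For positive integers $D$ and $S$, count the pairs $(z,u)\in P\times\Z_N$ such that $z$ is under both $[u-D,u+D]$ and $[u,u+S]$, and divide by $N$. For large $N$, this ratio is at most $2CD$. Passing to a subsequence, we may assume that it has a limit $\nu(D,S)$ for all $D$ and $S$. The limit is nondecreasing in $S$, so it has a finite supremum $\nu(D)$.

\smallskip\noindent
\emph{Step 1: Choosing a polygon.}
Put $m=3k-1$, $\Lambda=\lceil8Cm\rceil$, and $g_0=1$. For $0\le i\le m-3$, put $D_i=(\Lambda+1)g_i$ and choose a positive integer $g_{i+1}$ with
$$\nu(D_i)-\nu(D_i,g_{i+1})<\frac1{4m}.$$
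Then choose an integer $S_0\ge g_0+\dots+g_{m-2}$ with $S_0>8CmD_ig_i$ for all these $i$. None of these numbers depends on $N$.

Choose $y_m\in\Z_N$ and $S\in\{S_0+1,\dots,2S_0\}$ uniformly and independently. Put $y_0=y_m-S$ and $y_{i+1}=y_i+g_i$ for $0\le i\le m-2$. Each $y_i$ is uniform in $\Z_N$. For $0\le i\le m-3$, call $z\in P$ \emph{$i$-bad} if it is under $[y_i,y_m]$ but under neither $[y_{i+1},y_m]$ nor $[y_i,y_{i+2}]$. By monotonicity,
\begin{equation}\label{eq:S}
\text{for given $z$ and $y_m$, at most $g_i$ values of $S$ make $z$ an $i$-bad point.}
\end{equation}

First consider $i$-bad points with $d(z)>\Lambda g_i$. They have depth at most $2S_0$, so there are at most $CN/(\Lambda g_i)$ candidates. A candidate is under $[y_m-2S_0,y_m]$ with probability at most $2S_0/N$. By~\eqref{eq:S}, it is $i$-bad with probability at most $2g_i/N$. So the expected number of such points is at most $2C/\Lambda\le1/(4m)$.

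Now let $z$ be $i$-bad with $d(z)\le\Lambda g_i$. A shortest interval that $z$ is under overlaps $[y_i,y_m]$ and is not contained in $[y_{i+1},y_m]$. Hence $z$ is under $[y_m-D_i,y_m+D_i]$ or under $[y_i-D_i,y_i+D_i]$. By~\eqref{eq:S}, the expected number of points of the first kind is at most
$$CN\cdot\frac{2D_i}N\cdot\frac{g_i}{S_0}<\frac1{4m}.$$
A point of the second kind is under $[y_i,y_i+2S_0]$ but not under $[y_i,y_i+g_{i+1}]$. The expected number of these is at most
$$\nu(D_i,2S_0)-\nu(D_i,g_{i+1})+o(1)<\frac1{4m}+o(1).$$

Summing over $i$, we see that for large $N$ some choice of $y_0,\dots,y_m$ has no bad points. Fix this choice. Then
\begin{equation}\label{eq:ears}
\text{every point of $P$ under $[y_0,y_m]$ is under $[y_i,y_{i+2}]$ for some $0\le i\le m-2$.}
\end{equation}
Indeed, take the largest $i\le m-2$ such that the point is under $[y_i,y_m]$.

\smallskip\noindent
\emph{Step 2: Finding a hole.}
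Write $p_i=q_{y_i}$. From the interior of the polygon $p_0p_1\cdots p_m$, remove the closed triangles $p_ip_{i+1}p_{i+2}$ for $0\le i\le m-2$. What remains is an open convex set $R$. By~\eqref{eq:ears}, it contains no point of $P$.

If $1\le i<j\le m-1$ and $j-i\ge3$, then the segment $p_ip_j$ meets $R$. Indeed, the only removed triangles that meet its relative interior are $p_{i-1}p_ip_{i+1}$ and $p_{j-1}p_jp_{j+1}$. These are disjoint closed sets, and each contains an endpoint of the segment.

Let $R'\supseteq R$ be a maximal open convex set that contains no point of $P$. Each point of $P$ can be separated from $R'$ by a line through that point. By maximality, $R'$ is therefore an intersection of finitely many open half-planes, and we keep only those that define sides. Each of the $k$ points $p_1,p_4,\dots,p_{3k-2}$ is excluded by one of these half-planes. No half-plane excludes two of them, since the segment joining them meets $R$. So $R'$ has at least $k$ sides.

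Every side has a point of $P$ in its relative interior, for otherwise it could be moved slightly outward. Choose such a point on each of $k$ sides. These points are in strictly convex position, and the rest of their convex hull lies in $R'$. They form a $k$-hole, a contradiction.
\end{proof}

We prove Theorem~\ref{thm:color} by induction on $c$, the case $c=1$ being trivial. Let $c\ge2$, and put $M=\max\{M_{c-1},3\}$. Suppose that $P$ is a counterexample with $n$ points, where $n$ is large. Since $\lfloor(c-1)/2\rfloor+1\ge c/2$,
\begin{equation}\label{eq:half}
\text{every monochromatic triangle has at least $c/2$ interior points.}
\end{equation}
By induction, every island with at least $M$ points uses all $c$ colors.

Suppose that color $i$ has $n_i$ points, of which $v_i$ are vertices of their convex hull. A triangulation of this color class has $2n_i-v_i-2$ triangles, so~\eqref{eq:half} gives
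$$\frac c2(2n_i-v_i-2)\le n-n_i.$$
This also holds when $n_i\le2$. Summing over $i$ gives $\sum_iv_i\ge2n/c-2c$. Hence $P$ has at least $n/c^2$ points in convex position.

Divide these points, in cyclic order, into $N\ge n/(2c^2M)$ blocks of $M$ consecutive points, and discard the remainder. For $u\in\Z_N$, let $B_u$ be the convex hull of block $u$, and let $q_u$ be one of its vertices. The sets $B_u$ are pairwise disjoint, and each contains points of all $c$ colors. We measure depth with respect to the points $q_u$.

\begin{lemma}\label{lem:depth}
For $1\le D\le N/100$, the number of points $z\in P$ with $D\le d(z)<2D$ is $O(cn/D)$.
\end{lemma}

\begin{proof}
We may assume that $D\ge8$. Consider the triples $u<v<w$ in $\Z_N$ with $w-u\le4D$. Let $t(u,v,w)$ be the number of points of $P$ interior to $q_uq_vq_w$. Let $b(u,v,w)$ be the number of points of $P$ in the union of the three \emph{tubes}
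$$\conv(B_u\cup B_v),\qquad\conv(B_v\cup B_w),\qquad\conv(B_u\cup B_w).$$

\smallskip\noindent
\emph{Step 1: We have $t\le(c+1)b$ for every triple.}
Let $I$ be the set of points of $P$ that are in $q_uq_vq_w$ but in none of the tubes. As the vertices move within $B_u$, $B_v$, and $B_w$, the sides of the triangle stay in the tubes. So for every triangle with one vertex in each of these sets, the interior points outside the tubes are exactly those of $I$.

Some color appears at least $|I|/c$ times in $I$. Choose the three vertices to have this color. The resulting triangle contains at least $|I|/c$ points of its own color, so it splits into more than $2|I|/c$ monochromatic triangles. It contains at most $(1-1/c)|I|+b$ points of other colors. By~\eqref{eq:half},
$$|I|\le\left(1-\frac1c\right)|I|+b.$$
Hence $|I|\le cb$, and $t\le|I|+b\le(c+1)b$.

\smallskip\noindent
\emph{Step 2: The sum of $b$ over all triples is at most $200D^2n$.}
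Fix $z\in P$, and count the pairs $u<v$ with $v-u\le4D$ and $z\in\conv(B_u\cup B_v)$. At most $8D$ such pairs involve a block whose hull contains $z$.

Now consider the other pairs. Their intervals $[u,v]$ pairwise intersect, since disjoint runs of blocks have disjoint convex hulls. So they involve at most $8D+1$ blocks. The directions from $z$ to these sets $B_u$ form pairwise disjoint arcs of the circle. This is because removing $B_u$ from the convex hull of all the blocks leaves a convex set, which contains $z$ and every other $B_v$.

For each pair being counted, the arc of $B_u$ meets the antipode of the arc of $B_v$. Two families of at most $8D+1$ disjoint arcs have at most $16D+2$ intersecting pairs. In total, $z$ lies in at most $25D$ tubes. Each tube belongs to at most $8D$ triples, which proves the claim.

\smallskip\noindent
\emph{Step 3: A point of depth $d\in[D,2D)$ is counted by $t$ for at least $(D/8)^3$ triples.}
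Suppose that the point is under $[a,a+d]$. Take any integers $u,v,w$ with
$$a-\frac d8\le u\le a,\qquad\left|v-a-\frac d2\right|\le\frac d8,\qquad a+d\le w\le a+\frac{9d}8.$$
There are at least $d/8$ choices for each, and $w-u\le4D$. The point is under $[u,w]$. It is under neither $[u,v]$ nor $[v,w]$, since these intervals are shorter than $d$.

\smallskip
Together, the three steps bound the number of points in question by $(c+1)\cdot200D^2n/(D/8)^3=O(cn/D)$.
\end{proof}

Apply Lemma~\ref{lem:depth} with $D,2D,4D,\dots$, and recall that $n\le2c^2MN$. This verifies the hypothesis of Proposition~\ref{ppn:hole}, with $C$ depending only on $c$. So $P$ has a $(2c+1)$-hole when $n$ is large. Three of its vertices have the same color, and they span an empty triangle. This contradicts~\eqref{eq:half}. Together with the lower bound from~\cite{Basu}, this proves Theorem~\ref{thm:color}.\hfill$\Box$

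\begin{remark}
The proof depends on a strict inequality. A large color class inside a triangle of its own color yields two triangles per point, so these triangles contain about $(c-1)/2$ points on average, which is less than $c/2$. Convex quadrilaterals leave no such margin: by counting angles, $n$ points span at most $n$ of them with disjoint interiors. The same counting therefore does not decide the conjecture of~\cite{DHKS} that every large $2$-colored set in general position has a monochromatic $4$-hole.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Abel} Z.~Abel, B.~Ballinger, P.~Bose, S.~Collette, V.~Dujmovi\'c, F.~Hurtado, S.~D.~Kominers, S.~Langerman, A.~P\'or, and D.~R.~Wood. Every large point set contains many collinear points or an empty pentagon. \emph{Graphs Combin.} 27, 2011.

\bibitem{Aich} O.~Aichholzer, M.~Balko, T.~Hackl, J.~Kyn\v{c}l, I.~Parada, M.~Scheucher, P.~Valtr, and B.~Vogtenhuber. A superlinear lower bound on the number of 5-holes. \emph{J. Combin. Theory Ser. A} 173, 2020.

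\bibitem{ACNS} M.~Ajtai, V.~Chv\'atal, M.~Newborn, and E.~Szemer\'edi. Crossing-free subgraphs. \emph{Ann. Discrete Math.} 12, 1982. For the constant $1/64$, see~\cite{Mat}.

\bibitem{AS} O.~Astudillo-Marb\'an and O.~Sol\'e-Pi. There are many 5-holes. arXiv:2603.18484, 2026.

\bibitem{BF} I.~B\'ar\'any and Z.~F\"uredi. Empty simplices in Euclidean space. \emph{Canad. Math. Bull.} 30, 1987.

\bibitem{BK} I.~B\'ar\'any and G.~K\'arolyi. Problems and results around the Erd\H{o}s--Szekeres convex polygon theorem. In \emph{Discrete and Computational Geometry (JCDCG 2000)}, LNCS 2098, 2001.

\bibitem{BV} I.~B\'ar\'any and P.~Valtr. Planar point sets with a small number of empty convex polygons. \emph{Studia Sci. Math. Hungar.} 41, 2004.

\bibitem{Barat} J.~Bar\'at, V.~Dujmovi\'c, G.~Joret, M.~S.~Payne, L.~Scharf, D.~Schymura, P.~Valtr, and D.~R.~Wood. Empty pentagons in point sets with collinearities. \emph{SIAM J. Discrete Math.} 29, 2015.

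\bibitem{Basu} D.~Basu, K.~Basu, B.~B.~Bhattacharya, and S.~Das. Almost empty monochromatic triangles in planar point sets. \emph{Discrete Appl. Math.} 210, 2016.

\bibitem{Source} B.~B.~Bhattacharya, S.~Das, S.~S.~Islam, A.~Mohapatra, and S.~Sen. Large planar point sets contain 4 collinear points or almost 7-cliques, and related results. arXiv:2609.25727, 2026.

\bibitem{Many} B.~B.~Bhattacharya, S.~Das, S.~S.~Islam, A.~Mohapatra, and S.~Sen. Almost empty monochromatic triangles with many colors. arXiv:2609.12325, 2026.

\bibitem{Polygons} B.~B.~Bhattacharya, S.~Das, S.~S.~Islam, A.~Mohapatra, and S.~Sen. Almost empty monochromatic polygons in planar point sets. arXiv:2610.23920, 2026.

\bibitem{Bonnet} \'E.~Bonnet. Large finite point sets have 4 collinear points or a 6-clique. arXiv:2608.19468, 2026.

\bibitem{Cambie} S.~Cambie. Four collinear points or six visible points. arXiv:2609.21035, 2026.

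\bibitem{Crav} J.~Cravioto-Lagos, A.~C.~Gonz\'alez-Mart\'inez, T.~Sakai, and J.~Urrutia. On almost empty monochromatic triangles and convex quadrilaterals in colored point sets. \emph{Graphs Combin.} 35, 2019.

\bibitem{DHKS} O.~Devillers, F.~Hurtado, G.~K\'arolyi, and C.~Seara. Chromatic variants of the Erd\H{o}s--Szekeres theorem on points in convex position. \emph{Comput. Geom.} 26, 2003.

\bibitem{Garcia} A.~Garc\'ia. A note on the number of empty triangles. In \emph{Computational Geometry}, LNCS 7579, 2012.

\bibitem{KPW} J.~K\'ara, A.~P\'or, and D.~R.~Wood. On the chromatic number of the visibility graph of a set of points in the plane. \emph{Discrete Comput. Geom.} 34, 2005.

\bibitem{Mat} J.~Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.

\bibitem{Nicolas} C.~M.~Nicol\'as. Visibility sets, empty pentagons, and sufficient conditions for hexagons. arXiv:2610.23553, 2026.

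\bibitem{PRS} R.~Pinchasi, R.~Radoi\v{c}i\'c, and M.~Sharir. On empty convex polygons in a planar point set. \emph{J. Combin. Theory Ser. A} 113, 2006.

\bibitem{Szekely} L.~A.~Sz\'ekely. Crossing numbers and hard Erd\H{o}s problems in discrete geometry. \emph{Combin. Probab. Comput.} 6, 1997.

\bibitem{Valtr} P.~Valtr. A sufficient condition for the existence of large empty convex polygons. \emph{Discrete Comput. Geom.} 28, 2002.

\end{thebibliography}

\end{document}
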